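\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\ab}[1]{\|#1\|_{\mathrm{ab}}}

\begin{document}

\title[Uncomplemented ideals]{Uncomplemented ideals in separable C$^*$-algebras \\ and the Andersen--Ando lifting problem}
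\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the lifting problem of Andersen and Ando by showing that a closed two-sided ideal in a separable C$^*$-algebra need not be complemented as a Banach space. We also prove that $\mathrm C^*_r(\SL_3(\Z))$ fails Grothendieck's approximation property, and that every diffuse separable selfless W$^*$-probability space has an ultrapower containing a freely independent copy of this algebra with no bounded linear lifting.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{An74, An75}, Andersen and Ando investigated when the quotient map $q : A \to A/J$ of a C$^*$-algebra by a closed two-sided ideal has a \emph{bounded linear lifting}, that is, a bounded linear map $L : A/J \to A$ such that $q \circ L = \mathrm{id}$. This happens exactly when $J$ is complemented in $A$ as a Banach space. By their work and that of Choi--Effros \cite{CE77}, a lifting exists whenever $A/J$ is separable and has the bounded approximation property. Whether separability alone is enough has been an open problem since then. We refer to \cite[Section 2]{Pi20} for its history and to \cite{OR01} for the case of the ideal of compact operators.

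Two related questions are known to have a negative answer. There are uncomplemented $M$-ideals in separable Banach spaces (see \cite{HWW93}). Moreover, \emph{completely positive} liftings, which exist for separable nuclear quotients \cite{CE76}, do not exist in general \cite{An78, Wa91, HT05}. The latter obstructions say nothing about bounded maps. For instance, the quotient in \cite{HT05} is $\mathrm C^*_r(\F_2)$, which has the metric approximation property and therefore always lifts.

In this note, we answer the question of Andersen and Ando in the negative. Throughout, we set $\Gamma = \SL_3(\Z)$.

\begin{letterthm}\label{thm-lifting}
The following assertions hold.
\begin{enumerate}[{\rm (i)}]
\item For every discrete group $G$ that contains $\Gamma$, the kernel of the quotient map $\mathrm C^*(G) \to \mathrm C^*_r(G)$ is not complemented in $\mathrm C^*(G)$.
\item There is a separable unital $\mathrm C^*$-algebra $\KK(\ell^2) \subset A \subset \BB(\ell^2)$ in which $\KK(\ell^2)$ is not complemented.
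\end{enumerate}
\end{letterthm}

In particular, these quotient maps have no positive linear lifting. The algebra in (ii) is of the kind used by Wassermann \cite{Wa91} to rule out completely positive liftings.

A Banach space has the \emph{approximation property} if its identity map is a limit of finite rank operators, uniformly on compact sets. Szankowski \cite{Sz81} proved that $\BB(\ell^2)$ fails this property. Lafforgue--de la Salle \cite{LdS11} proved that the exact C$^*$-algebra $\mathrm C^*_r(\Gamma)$ fails the stronger operator space approximation property. The estimate behind Theorem \ref{thm-lifting} also settles the Banach space question.

\begin{letterthm}\label{thm-AP}
Let $B$ be a unital $\mathrm C^*$-algebra with a tracial state $\tau$. Assume that there is a homomorphism $\rho : \Gamma \to \mathscr U(B)$ such that $\tau(\rho(g)) = 0$ for all $g \neq e$. Then neither $B$ nor the predual of $\pi_\tau(B)''$ has the approximation property.
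\end{letterthm}

Thus $\mathrm C^*_r(G)$, $\mathrm C^*(G)$ and the Fourier algebra of $G$ fail the approximation property whenever $G$ contains $\SL_3(\Z)$. As far as we know, no reduced group C$^*$-algebra was known to fail it. Theorem \ref{thm-AP} also applies to $\prod_n \mathrm M_n(\C)$, which is complemented in $\BB(\ell^2)$, and so it contains Szankowski's theorem.

The lifting problem is a question about ultrapowers, which are also studied by Houdayer--Marrakchi \cite{HM25}. Let $\varphi$ be a faithful normal state on a von Neumann algebra $M$. They call $(M, \varphi)$ \emph{selfless} if the diagonal embedding of $M$ into some ultrapower $(M, \varphi)^{\mathcal U}$ extends to an embedding with expectation of $(M, \varphi) \ast (M, \varphi)$. Building on Popa's theorem \cite{Po95}, they prove that a diffuse separable $(M,\varphi)$ is selfless exactly when its bicentralizer is trivial. Their proof is a diagonal argument: $\varphi$ is approximated by states for which the required structure exists exactly, and these structures are assembled in an iterated ultrapower.

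Similarly, we approximate the canonical trace of $\Gamma$ by the traces of the congruence quotients. Each quotient carries an exact obstruction whose constants do not depend on the quotient, so that it survives the diagonal limit. Theorem \ref{thm-lifting} uses only this obstruction. Selflessness itself enters in the next result, where a \emph{lifting} of a subspace of an ultrapower means a linear choice of representing families.

\begin{letterthm}\label{thm-selfless}
Let $(M, \varphi)$ be a diffuse separable selfless $\mathrm W^*$-probability space. There are a nonprincipal ultrafilter $\mathcal W$ on a countable set and inclusions with expectation
$$(M, \varphi) \subset (M, \varphi) \ast (\rL(\Gamma), \tau_\Gamma) \subset (M, \varphi)^{\mathcal W},$$
whose composition is the diagonal embedding, such that $\mathrm C^*_r(\Gamma) \subset M^{\mathcal W}$ has no bounded lifting.
\end{letterthm}

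Together with \cite{Po95}, \cite[Theorem A]{HM25} and the recent solution of Connes' bicentralizer problem \cite[Theorem C]{HM26}, this gives the following.

\begin{lettercor}
Theorem \ref{thm-selfless} applies to every separable type ${\rm II_1}$ factor with its trace, and to every separable type ${\rm III_1}$ factor with any faithful normal state.
\end{lettercor}

Two ideas are borrowed. Comparing a sequence of averaged diagonal coefficients of an operator goes back to Enflo \cite{En73} and Szankowski \cite{Sz81}. The products of six averages along root subgroups, and the way of deforming them inside Heisenberg subgroups, come from Oppenheim's work on Banach property (T) \cite{Op23} (see also \cite{dLdS23}). Our main observation is that each of these deformations can be carried out inside translates of \emph{abelian} subgroups, where it reduces to a quadratic Weyl sum. On an abelian subgroup, boundedness of a linear map is all that one needs.

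\section{Proof of Theorem \ref{thm-lifting}}

For $\nu = \sum_g \nu(g) g \in \C[\Gamma]$ and a function $f$ on $\Gamma$, we write $f(\nu) = \sum_g \nu(g) f(g)$. If $H < \Gamma$ is an abelian subgroup and $\nu \in \C[H]$, we set $\|\nu\|_H = \sup_{\chi \in \widehat H} |\chi(\nu)|$. This is the norm of $\nu$ in $\mathrm C^*(H)$. For arbitrary $\nu \in \C[\Gamma]$, define
$$\ab{\nu} = \inf \Big\{ \sum_j \|\nu_j\|_{H_j} \;:\; \nu = \sum_j g_j \nu_j g_j' \Big\},$$
where the sums are finite, $g_j, g_j' \in \Gamma$, the subgroups $H_j < \Gamma$ are abelian and $\nu_j \in \C[H_j]$. For every unitary representation $\pi$ of $\Gamma$ and all $\alpha, \beta, \nu \in \C[\Gamma]$, we have
\begin{equation}\label{eq-norm}
\|\pi(\nu)\| \leq \ab{\nu} \leq \|\nu\|_1 \quad \text{and} \quad \ab{\alpha \nu \beta} \leq \|\alpha\|_1 \, \ab{\nu} \, \|\beta\|_1 .
\end{equation}

\begin{lem}\label{lem-diagonal}
Let $B$ be a unital $\mathrm C^*$-algebra and let $(Q, \tau)$ be a von Neumann algebra with a normal tracial state. Let $\rho : \Gamma \to \mathscr U(B)$ and $\pi : \Gamma \to \mathscr U(Q)$ be homomorphisms. For a bounded linear map $T : B \to Q$, set
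$$f_T(g) = \tau \big( T(\rho(g)) \, \pi(g)^* \big), \quad g \in \Gamma.$$
Then $|f_T(\nu)| \leq \|T\| \, \ab{\nu}$ for every $\nu \in \C[\Gamma]$.
\end{lem}

\begin{proof}
For $g, g' \in \Gamma$, the map $T'(x) = \pi(g)^* T(\rho(g) x \rho(g')) \pi(g')^*$ has the same norm as $T$, and $f_T(ghg') = f_{T'}(h)$ for all $h \in \Gamma$. It therefore suffices to show that $|f_T(\nu)| \leq \|T\| \, \|\nu\|_H$ when $H$ is abelian and $\nu \in \C[H]$.

Let $E$ be the spectral measure of $\pi|_H$ on $\widehat H$. It takes values in $Q$. Given $\delta > 0$, choose a finite Borel partition $(\Omega_j)$ of $\widehat H$ and points $\chi_j \in \Omega_j$ such that $|\chi(h) - \chi_j(h)| \leq \delta$ for all $\chi \in \Omega_j$ and all $h$ in the support of $\nu$. For such $h$, we have $\|\pi(h)^* - \sum_j \overline{\chi_j(h)} E(\Omega_j)\| \leq \delta$. Put $\nu_j = \sum_h \overline{\chi_j(h)} \nu(h) h$, so that $\|\rho(\nu_j)\| \leq \|\nu_j\|_H = \|\nu\|_H$. Up to an error of at most $\delta \|T\| \|\nu\|_1$, the number $f_T(\nu)$ equals
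$$\sum_j \tau \big( T(\rho(\nu_j)) E(\Omega_j) \big).$$
The modulus of this sum is at most $\|T\| \, \|\nu\|_H \sum_j \tau(E(\Omega_j)) = \|T\| \, \|\nu\|_H$. It remains to let $\delta \to 0$.
\end{proof}

For $g \in \Gamma$ and an integer $d \geq 0$, set
$$g[d] = 2^{-d} \sum_{s = 0}^{2^d - 1} g^s \in \C[\Gamma].$$
Note that $\|g^r g[d] - g[d]\|_1 \leq 2 |r| 2^{-d}$ for all $r \in \Z$. We call $(x, z, y) \in \Gamma^3$ a \emph{Heisenberg triple} if $z$ commutes with $x$ and $y$, and $yx = xyz^{\epsilon}$ for some $\epsilon \in \{\pm 1\}$. In that case, $y^t x^s = x^s y^t z^{\epsilon st}$ for all $s, t \in \Z$, and $(y, z, x)$ is a Heisenberg triple as well.

\begin{lem}\label{lem-heisenberg}
Let $(x, z, y)$ be a Heisenberg triple and let $a, b, c \geq 0$ be integers.
\begin{enumerate}[{\rm (i)}]
\item We have $\| x[a] z[c] y[b] - y[b] z[c] x[a] \|_1 \leq 2 \cdot 2^{a + b - c}$.
\item If $k \geq 1$ is an integer and $\min(a, b, c, a + b - c) \geq 7k$, then
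$$\ab{x[a] z[c] y[b] - x[a] z[c+1] y[b]} \leq 8 \cdot 2^{-k}.$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) The element $y[b] z[c] x[a]$ is the average of $x^s y^t z^{\epsilon st} z[c]$ over $0 \leq s < 2^a$ and $0 \leq t < 2^b$. Removing the factor $z^{\epsilon st}$ changes each term by at most $2 \cdot 2^{a+b-c}$ in $\ell^1$-norm.

(ii) Set $D = z[c] - z[c+1] = \frac12 (1 - z^{2^c}) z[c]$, so that $\|D\|_1 \leq 1$. The assumption allows us to choose integers
$$0 \leq i \leq a - 6k \quad \text{and} \quad 0 \leq j \leq b - 6k \quad \text{with} \quad i + j = c - 6k - 1.$$
Set $S = 2^{5k}$ and
$$h_s = x^{2^i s} y^{2^j s} \quad (s \in \Z), \qquad \sigma = \frac1S \sum_{s = 0}^{S-1} h_s .$$
Since $2^i S \leq 2^{a-k}$ and $2^j S \leq 2^{b-k}$, we have $\|x[a] \sigma y[b] - x[a] y[b]\|_1 \leq 4 \cdot 2^{-k}$. As $D$ commutes with $x$ and $y$, it follows from \eqref{eq-norm} that
$$\ab{x[a] D y[b]} \leq 4 \cdot 2^{-k} + \ab{\sigma D}.$$
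For all $r, s \in \Z$, we have
\begin{equation}\label{eq-quadratic}
h_s h_r = h_{s+r} \, z^{\epsilon 2^{i+j} sr}.
\end{equation}
The right hand side is symmetric in $r$ and $s$. Hence $z$ and the elements $h_s$ generate an abelian group $H$, and $\sigma D \in \C[H]$. It remains to show that $|\chi(\sigma) \chi(D)| \leq 4 \cdot 2^{-k}$ for every $\chi \in \widehat H$. Write $\chi(z) = \exp(2 \pi \mathrm i \theta)$ with $|\theta| \leq \frac12$. We distinguish three cases.

If $2^c |\theta| < 2^{-k}$, then $|\chi(D)| \leq \frac12 |1 - \chi(z)^{2^c}| \leq \pi 2^c |\theta| \leq 4 \cdot 2^{-k}$.

If $2^c |\theta| > 2^{k}$, then $|\chi(D)| \leq |\chi(z[c])| \leq (2^{c+1} |\theta|)^{-1} \leq 2^{-k}$.

In the remaining case, the number $\beta = 2^{i+j} \theta$ satisfies $2^{-7k-1} \leq |\beta| \leq 2^{-5k-1}$. By \eqref{eq-quadratic}, we have $\chi(h_{s+r}) \overline{\chi(h_s)} = \chi(h_r) \exp(-2 \pi \mathrm i \epsilon \beta r s)$. For $0 < |r| < S$, we have $|\beta r| \leq \frac12$, so the sum of this expression over any interval of integers $s$ has modulus at most $(2 |\beta r|)^{-1}$. Expanding the square, we obtain
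$$|\chi(\sigma)|^2 \leq \frac{1}{S^2} \Big( S + \sum_{r = 1}^{S-1} \frac{1}{|\beta| r} \Big) \leq 2^{-5k} + 2 (1 + 4k) 2^{-3k} \leq 6 \cdot 2^{-2k}.$$
Thus $|\chi(\sigma)| \leq 3 \cdot 2^{-k}$, which finishes the proof.
\end{proof}

Denote by $e_{ij} \in \Gamma$ the elementary matrices and set
$$(u_1, \dots, u_6) = (e_{12}, e_{13}, e_{23}, e_{21}, e_{31}, e_{32}).$$
The Steinberg relations show that $(u_{i-1}, u_i, u_{i+1})$ is a Heisenberg triple for every $i \in \Z/6\Z$. Let $U = \langle u_1, u_2, u_3 \rangle$ be the group of upper unitriangular matrices. Define the probability measures
\begin{align*}
W(a, b, c) &= u_1[a] \, u_2[b] \, u_3[c] \, u_4[c] \, u_5[b] \, u_6[a], \\
W'(a, b, c) &= u_3[c] \, u_2[b] \, u_1[a] \, u_6[a] \, u_5[b] \, u_4[c],
\end{align*}
and put $\mu_n = W(n, 3n, n)$ for $n \geq 7$.

\begin{lem}\label{lem-cauchy}
There is a sequence $\varepsilon_n \to 0$ with the following properties.
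\begin{enumerate}[{\rm (i)}]
\item We have $\ab{\mu_m - \mu_n} \leq \varepsilon_n$ for all $m \geq n \geq 7$.
\item If a unitary representation $\pi$ of $\Gamma$ has no nonzero $U$-invariant vector, then $\|\pi(\mu_n)\| \leq \varepsilon_n$ for all $n \geq 7$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix $n \geq 7$ and set $\eta = 8 \cdot 2^{-\lfloor n/7 \rfloor}$. In both $W$ and $W'$, any three consecutive factors come from a Heisenberg triple. We may thus change the parameter of any of the four inner factors by using Lemma \ref{lem-heisenberg}(ii) and \eqref{eq-norm}. Doing so for two factors in succession gives
\begin{align*}
\ab{W(a, b, d+1) - W(a, b, d)} &\leq 2\eta && \text{if } b, d \geq n, \\
\ab{W'(d+1, b, c) - W'(d, b, c)} &\leq 2\eta && \text{if } b, d \geq n, \\
\ab{W(a, d+1, c) - W(a, d, c)} &\leq 2\eta && \text{if } a, c, d, a + c - d \geq n.
\end{align*}
Lemma \ref{lem-heisenberg}(i), applied to the first three and to the last three factors, gives
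$$\|W(a, b, c) - W'(a, b, c)\|_1 \leq 4 \cdot 2^{a + c - b}.$$
We now pass from $\mu_n$ to $\mu_{n+1}$ along the following path, changing one parameter by one unit at a time:
\begin{align*}
W(n, 3n, n) &\to W(n, 3n, 3n+3) \to W(n, 3n+3, 3n+3) \\
&\to W(n, 3n+3, n+1) \to W'(n, 3n+3, n+1) \\
&\to W'(n+1, 3n+3, n+1) \to W(n+1, 3n+3, n+1).
\end{align*}
There are $(2n+3) + 3 + (2n+2) + 1 = 4n + 9$ unit changes, each covered by one of the three inequalities above. The two switches between $W$ and $W'$ cost at most $3 \cdot 2^{-n} \leq \eta$ in total. Therefore
$$\ab{\mu_{n+1} - \mu_n} \leq (8n + 19) \eta \leq 16 (8n + 19) 2^{-n/7},$$
and we can take $\varepsilon_n = \sum_{l \geq n} 16 (8l + 19) 2^{-l/7}$.

(ii) Let $P_i$ be the projection onto the vectors fixed by $\pi(u_i)$. By the mean ergodic theorem, $\pi(\mu_m) \to P_1 P_2 \cdots P_6$ strongly. The projection $P_2$ commutes with $\pi(u_1)$ and $\pi(u_3)$, and these two unitaries commute on its range. Hence $P_1 P_2 P_3$ is the projection onto the $U$-invariant vectors, which is zero. So $\pi(\mu_m) \to 0$ strongly. Since $\|\pi(\mu_m) - \pi(\mu_n)\| \leq \varepsilon_n$ for all $m \geq n$, we get $\|\pi(\mu_n)\| \leq \varepsilon_n$.
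\end{proof}

The next lemma is the obstruction carried by each finite quotient. We denote by $\tr$ the normalized trace on a matrix algebra.

\begin{lem}\label{lem-obstruction}
Let $\rho : \Gamma \to \mathscr U(B)$ be a homomorphism into the unitary group of a unital $\mathrm C^*$-algebra, and let $\pi$ be a unitary representation of $\Gamma$ on a nonzero finite dimensional space $\mathscr H$. Assume that $\|(\rho \otimes \overline \pi)(\mu_m)\| \to 0$. Then for every bounded linear map $T : B \to \BB(\mathscr H)$, the function $f_T(g) = \tr(T(\rho(g)) \pi(g)^*)$ satisfies
$$|f_T(\mu_n)| \leq \varepsilon_n \|T\| \quad \text{for all } n \geq 7.$$
The assumption holds for every $\pi$ when $B = \mathrm C^*_r(\Gamma)$ and $\rho = \lambda$ is the regular representation.
\end{lem}

\begin{proof}
Since $\mathscr H$ is finite dimensional, the formula $\omega(x \otimes \overline y) = \tr(T(x) y^*)$ defines a bounded functional on $B \otimes \BB(\overline{\mathscr H})$. We have no useful bound on its norm, but we only need that $f_T(\mu_m) = \omega((\rho \otimes \overline \pi)(\mu_m)) \to 0$. By Lemmas \ref{lem-diagonal} and \ref{lem-cauchy}(i), we have $|f_T(\mu_n) - f_T(\mu_m)| \leq \varepsilon_n \|T\|$ for all $m \geq n$. Letting $m \to \infty$ gives the inequality.

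Finally, $\lambda \otimes \overline \pi$ is a multiple of $\lambda$. It has no nonzero $U$-invariant vector because $U$ is infinite, so Lemma \ref{lem-cauchy}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lifting}]
(i) The inclusions $\mathrm C^*(\Gamma) \subset \mathrm C^*(G)$ and $\mathrm C^*_r(\Gamma) \subset \mathrm C^*_r(G)$ have canonical conditional expectations, which are compatible with the quotient maps. A bounded lifting for $G$ thus yields one for $\Gamma$, and we may assume that $G = \Gamma$.

Suppose that $L : \mathrm C^*_r(\Gamma) \to \mathrm C^*(\Gamma)$ is a bounded linear lifting of the quotient map $q$. For each prime $p$, let $\pi_p$ be the regular representation of $\SL_3(\Z/p\Z)$, viewed as a representation of $\mathrm C^*(\Gamma)$. As $p \to \infty$, the states $\tr \circ \, \pi_p$ converge to $\tau_\Gamma \circ q$ on $\Gamma$, and hence pointwise on $\mathrm C^*(\Gamma)$. For every $g \in \Gamma$, it follows that
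$$f_p(g) := \tr \big( \pi_p(L(\lambda(g))) \pi_p(g)^* \big) \longrightarrow \tau_\Gamma \big( \lambda(g) \lambda(g)^* \big) = 1.$$
Lemma \ref{lem-obstruction}, applied to $T = \pi_p \circ L$, gives $|f_p(\mu_n)| \leq \varepsilon_n \|L\|$ for all $p$ and $n$. Since $\mu_n$ is a finitely supported probability measure, letting $p \to \infty$ yields $1 \leq \varepsilon_n \|L\|$ for all $n \geq 7$. This is a contradiction.

(ii) For each prime $p$, the group $\operatorname{GL}_3(\Z/p\Z)$ has a cuspidal representation \cite{Gr55}. In particular, it has a nonzero finite dimensional unitary representation with no nonzero vector fixed by the upper unitriangular matrices. Let $\pi_p : \Gamma \to \mathscr U(\mathscr H_p)$ now denote its composition with reduction modulo $p$. Set
$$\mathscr H = \bigoplus_p \mathscr H_p, \qquad \pi = \bigoplus_p \pi_p, \qquad A = \mathrm C^*(\pi(\Gamma)) + \KK(\mathscr H).$$
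Then $A$ is a separable unital C$^*$-algebra. Put $B = A/\KK(\mathscr H)$ and let $\rho(g) \in B$ be the image of $\pi(g)$.

Let $p \neq p'$ be primes. By the Chinese remainder theorem, $U$ maps onto the product of its reductions modulo $p$ and modulo $p'$. So $\pi_{p'} \otimes \overline{\pi_p}$ has no nonzero $U$-invariant vector. The element $(\rho \otimes \overline{\pi_p})(\mu_m)$ is the image modulo compact operators of $\bigoplus_{p' \neq p} (\pi_{p'} \otimes \overline{\pi_p})(\mu_m)$. By Lemma \ref{lem-cauchy}(ii), its norm is at most $\varepsilon_m$. Hence Lemma \ref{lem-obstruction} applies to $\rho$ and $\pi_p$.

Suppose that $L : B \to A$ is a bounded linear lifting, and let $T_p(x)$ be the compression of $L(x)$ to $\mathscr H_p$. For every $g \in \Gamma$, the operator $L(\rho(g)) - \pi(g)$ is compact. Therefore $\|T_p(\rho(g)) - \pi_p(g)\| \to 0$ and $f_{T_p}(g) \to 1$ as $p \to \infty$. As in (i), we obtain $1 \leq \varepsilon_n \|L\|$ for all $n \geq 7$, which is a contradiction.
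\end{proof}

\section{Proof of Theorem \ref{thm-AP}}

\begin{proof}
We use the following standard fact (see \cite[Chapter 4]{Ry02}). If one of two Banach spaces $X$ and $Y$ has the approximation property, then the functionals $x^* \otimes y^*$, for $x^* \in X^*$ and $y^* \in Y^*$, separate the points of the projective tensor product $X \mathbin{\widehat\otimes} Y$.

Set $Q = \pi_\tau(B)''$ and $\pi = \pi_\tau \circ \rho$, and keep the notation $\tau$ for the normal trace on $Q$. Define
$$t_n = \sum_{g \in \Gamma} \mu_n(g) \, \tau(\, \cdot \, \pi(g)^*) \otimes \rho(g) \in Q_\ast \otimes B.$$
The dual of $Q_\ast \mathbin{\widehat\otimes} B$ is isometrically the space of bounded linear maps $T : B \to Q$, and $\langle t_n, T \rangle = f_T(\mu_n)$. By Lemmas \ref{lem-diagonal} and \ref{lem-cauchy}(i), the sequence $(t_n)$ converges to some $t \in Q_\ast \mathbin{\widehat\otimes} B$. For $T = \pi_\tau$, we have $f_T = 1$. So $\langle t, \pi_\tau \rangle = 1$ and $t \neq 0$.

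Now let $T(x) = \omega(x) y$, where $\omega \in B^*$ and $y \in Q$. The family $(\pi(g))_{g \in \Gamma}$ is orthonormal in $\rL^2(Q, \tau)$. By the Cauchy--Schwarz and Bessel inequalities,
$$|f_T(\mu_n)| \leq \|\omega\| \sum_g \mu_n(g) \, |\tau(y \pi(g)^*)| \leq \|\omega\| \, \|y\|_2 \, \|\mu_n\|_{\ell^2(\Gamma)}.$$
Lemma \ref{lem-cauchy}(ii) gives $\|\mu_n\|_{\ell^2(\Gamma)} \leq \|\lambda(\mu_n)\| \leq \varepsilon_n$. Hence $\langle t, y \otimes \omega \rangle = 0$ for all $y$ and $\omega$, and neither $Q_\ast$ nor $B$ has the approximation property.
\end{proof}

\section{Proof of Theorem \ref{thm-selfless}}

\begin{proof}
We use the identification $(M^{\mathcal U})^{\mathcal V} = M^{\mathcal V \otimes \mathcal U}$ of \cite[Proposition 2.5]{AHHM20}. By \cite[Theorem A]{HM25}, selflessness implies that the diagonal embedding of $(M, \varphi)$ into some ultrapower over $\N$ extends to an embedding with expectation of $(M, \varphi) \ast (\rL(\Z), \tau_\Z)$. Applying this twice, as in the proof of that theorem, we obtain a nonprincipal ultrafilter $\mathcal U$ on a countable set $I$ such that
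$$(M, \varphi) \subset (M, \varphi) \ast (\rL(\F_2), \tau_{\F_2}) \subset (M, \varphi)^{\mathcal U},$$
where $\F_2$ is the free group on two generators.

For each prime $p$, let $\pi_p$ be the regular representation of $\SL_3(\Z/p\Z)$. Choose a unital copy $Q_p \subset \rL(\F_2)$ of the matrix algebra $\BB(\ell^2(\SL_3(\Z/p\Z)))$. Then $Q_p$ lies in the centralizer of $\varphi^{\mathcal U}$ and is free from $M$. Let $\mathcal V$ be a nonprincipal ultrafilter on the set of primes, and set $\mathcal W = \mathcal V \otimes \mathcal U$. The unitaries
$$v_g = (\pi_p(g))^{\mathcal V} \in (M^{\mathcal U})^{\mathcal V} = M^{\mathcal W}, \quad g \in \Gamma,$$
form a representation of $\Gamma$ in the centralizer of $\varphi^{\mathcal W}$. If $g \neq e$, then $\tr(\pi_p(g)) = 0$ for all large $p$. Hence the $v_g$ generate a copy of $(\rL(\Gamma), \tau_\Gamma)$ that is free from $M$. The algebra $M \vee \rL(\Gamma)$ is globally invariant under the modular group of $\varphi^{\mathcal W}$, so it is with expectation. This gives the required inclusions.

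Next, we construct linear contractions $E_p : \ell^\infty(I, M) \to Q_p$. For $x = (x_i) \in \ell^\infty(I, M)$ and $y = (y_i)^{\mathcal U} \in Q_p$, the limit $\lim_{i \to \mathcal U} \varphi(x_i y_i^*)$ does not depend on the representative of $y$. So there is a unique $E_p(x) \in Q_p$ such that
$$\tr(E_p(x) y^*) = \lim_{i \to \mathcal U} \varphi(x_i y_i^*) \quad \text{for all } y \in Q_p.$$
Write $y^* = b a^*$ with $a, b \in Q_p$ and $\|a\|_2 \|b\|_2 = \tr(|y|)$, and choose representatives $(a_i)$ and $(b_i)$. Since $a$ is in the centralizer of $\varphi^{\mathcal U}$, we have $\lim_{i \to \mathcal U} \|a_i^* \varphi - \varphi a_i^*\| = 0$ (see \cite[Lemma 4.36]{AH14}). It follows that
$$|\tr(E_p(x) y^*)| = \lim_{i \to \mathcal U} |\varphi(a_i^* x_i b_i)| \leq \|x\| \, \tr(|y|).$$
Thus $\|E_p(x)\| \leq \|x\|$.

Suppose that $L = (L_{p, i})$ is a bounded lifting of $\mathrm C^*_r(\Gamma) \subset M^{\mathcal W}$. Define $T_p : \mathrm C^*_r(\Gamma) \to Q_p$ by $T_p(x) = E_p((L_{p,i}(x))_{i \in I})$, so that $\|T_p\| \leq \|L\|$. Fix $g \in \Gamma$ and represent each $\pi_p(g) \in M^{\mathcal U}$ by contractions $(w_{p,i})_{i \in I}$. The families $(w_{p,i})$ and $(L_{p,i}(\lambda(g)))$ both represent $v_g$, so
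$$\lim_{p \to \mathcal V} f_{T_p}(g) = \lim_{p \to \mathcal V} \lim_{i \to \mathcal U} \varphi \big( L_{p,i}(\lambda(g)) \, w_{p,i}^* \big) = \varphi^{\mathcal W}(v_g v_g^*) = 1.$$
By Lemma \ref{lem-obstruction}, we have $|f_{T_p}(\mu_n)| \leq \varepsilon_n \|L\|$ for all $p$ and $n$. Taking the limit along $\mathcal V$ gives $1 \leq \varepsilon_n \|L\|$ for all $n \geq 7$, which is a contradiction.
\end{proof}

\begin{remark}
Lemma \ref{lem-obstruction} uses that $\pi$ is a genuine representation of $\Gamma$, because $\mu_m$ is tested for arbitrarily large $m$ while $\pi$ stays fixed. For this reason, we do not know whether \emph{every} embedding of $\rL(\Gamma)$ into an ultrapower of the hyperfinite type ${\rm II_1}$ factor fails to lift on $\mathrm C^*_r(\Gamma)$. Our method also does not decide Pisier's conjecture \cite{Pi20} that some QWEP von Neumann algebra is not remotely injective, which he proposed as a route to the lifting problem. The factor $\rL(\SL_3(\Z))$ is a natural candidate.
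\end{remark}

\end{document}
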